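# The Gibbs–Thomson formula for the Ising lattice gas in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Biskup, Chayes and Kotecký derived the Gibbs–Thomson formula in the droplet formation regime heuristically in all dimensions, and proved it in dimension two. We prove it for the Ising lattice gas in every dimension $d\ge2$ and at every subcritical temperature, together with the droplet formation transition on which it rests. Our pressure formula holds for arbitrarily small enlargements of the box, down to one lattice layer. We also obtain the Gibbs–Thomson shift of the one-particle chemical potential and of every local observable of the vapour.

## 1. Introduction

### 1.1 Setting

Fix $d\ge2$. For finite $\Lambda\subset\mathbb Z^d$, extend $n\in\{0,1\}^\Lambda$ by zero and put $N_\Lambda=\sum_xn_x$. Define
$$Z_C(N,\Lambda)=\sum_{n:\,N_\Lambda=N}e^{\beta\sum_{\langle x,y\rangle}n_xn_y},\qquad Z_G(\Lambda)=\sum_Ne^{\beta\mu_tN}Z_C(N,\Lambda),$$
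where $\mu_t=-d$ is the coexistence value. Let $P_\Lambda$ be the grand canonical measure, and write $P_\Lambda(N)=P_\Lambda(N_\Lambda=N)$. The spins $1-2n_x$ form a zero-field Ising model with plus boundary condition. We fix any $\beta>\beta_c$.

The gas and liquid states $\langle\cdot\rangle_g,\langle\cdot\rangle_l$ have densities $\rho_g<\frac12<\rho_l$. Put $m=\rho_l-\rho_g$. For a local function $f$, let $f_x$ be its translate by $x$, and set
$$\chi_f=\sum_y\langle f;n_y\rangle_g,\qquad \kappa=\chi_{n_0}>0,\qquad \beta p_\infty=\lim|\Lambda|^{-1}\log Z_G(\Lambda).$$
Let $\mathcal W(U)=\int_{\partial^*U}\tau$ be the Wulff functional, with $\beta$ absorbed into the surface tension $\tau$. Let $W$ be the Wulff shape of unit volume, $w=\mathcal W(W)$, and $\alpha=(d-1)/d$.

Consider boxes $\Lambda=\prod_i[1,L_i]$ with all $L_i\asymp L\to\infty$. The *droplet formation regime* is
$$V=|\Lambda|,\qquad R=\lfloor V^{1/(d+1)}\rfloor,\qquad \frac{N-\rho_gV}{R^d}\to s\in(0,\infty).\tag{1}$$
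The variational problem of [BCK1] is
$$J(s)=\min_{u\ge0}\Big\{wu^\alpha+\frac{(s-mu)^2}{2\kappa}\Big\}.\tag{2}$$
With $u=\lambda s/m$, this amounts to minimizing $\lambda^\alpha+\Delta(1-\lambda)^2$. The parameter and its critical value are
$$\Delta=\frac{m^2}{2\kappa w}\Big(\frac sm\Big)^{\frac{d+1}d},\qquad \Delta_c=\frac1d\Big(\frac{d+1}2\Big)^{\frac{d+1}d}.$$
The minimizer is $u=0$ for $\Delta<\Delta_c$. It is unique and positive for $\Delta>\Delta_c$. At $\Delta_c$ the minimizers are $\lambda=0$ and $\lambda=2/(d+1)$. For a minimizer $u$, put
$$\theta=\frac{s-mu}\kappa,\qquad\text{so that}\qquad\theta=\frac{d-1}d\,\frac w{m\,u^{1/d}}\quad\text{if }u>0.\tag{3}$$

### 1.2 Previous results

For $d=2$, Biskup, Chayes and Kotecký proved in [BCK2] that (2) governs droplet formation. In [BCK3] they deduced the Gibbs–Thomson formulas for the density and the pressure when $\Delta>\Delta_c$. Their pressure is measured by enlarging the box by a volume proportional to that of the droplet, and they leave smaller enlargements untreated. For $d\ge3$ their derivation is heuristic.

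Deviations away from the scale (1) were studied in [DS, IS]. For $d\ge3$, the Wulff construction of [B1, CP], valid for all $\beta>\beta_c$ by [B2, B3], describes macroscopic droplets. It determines densities only up to $o(1)$, so it does not detect the Gibbs–Thomson correction.

To my knowledge, [BCK2, BCK3] remain the best results in the regime (1). I know of no proof of either the transition or the formula for $d\ge3$, even at low temperature.

### 1.3 New results

We define the droplet by majority rule. Put
$$\ell=\lceil\log^2V\rceil,\qquad j=\ell^{d+2}.$$
A *cell* is a lattice cube $jz+[0,j)^d$ with $z\in\mathbb Z^d$. The *droplet* $D$ is the union of the cells contained in $\Lambda$ in which more than half of the sites are occupied. For $X\subset\mathbb Z^d$ write $\hat X=R^{-1}(X+[0,1)^d)\subset\mathbb R^d$. For continuous $\psi$ on $[0,1]^d$ write $\psi_x=\psi(x_1/L_1,\dots,x_d/L_d)$.

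**Theorem 1.** *Let $d\ge2$ and $\beta>\beta_c$, and assume (1).*

*(a) $R^{1-d}\log P_\Lambda(N)\to-J(s)$.*

*(b) Fix $f$, $\psi$ and $\epsilon>0$. There is $c>0$ such that, for large $L$, the following has probability at least $1-e^{-cR^{d-1}}$ under $P_\Lambda(\cdot\mid N_\Lambda=N)$. For some minimizer $u$ of (2) and some $z\in\mathbb R^d$,*
$$|\hat D\,\triangle\,(z+u^{1/d}W)|\le\epsilon,\qquad\Big|\sum_{x\in D}(f_x-\langle f\rangle_l)\Big|\le\epsilon R^d,$$
$$\Big|\frac1{|\Lambda\setminus D|}\sum_{x\in\Lambda\setminus D}\psi_x(f_x-\langle f\rangle_g)-\frac{\theta\chi_f}R\int\psi\Big|\le\frac\epsilon R.$$

Define the canonical chemical potential and, for a box $\Lambda'\supsetneq\Lambda$, the canonical pressure by
$$\beta\mu_{N,\Lambda}=\log\frac{Z_C(N,\Lambda)}{Z_C(N+1,\Lambda)},\qquad \beta p_{\Lambda,\Lambda'}=\frac1{|\Lambda'\setminus\Lambda|}\log\frac{Z_C(N,\Lambda')}{Z_C(N,\Lambda)}.$$

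**Theorem 2.** *Assume also that $\Delta\ne\Delta_c$.*

*(a) $\beta(\mu_{N,\Lambda}-\mu_t)=(\theta+o(1))/R$.*

*(b) For every $\epsilon>0$ there is $\eta_0>0$ such that, for large $L$ and every box $\Lambda'\supsetneq\Lambda$ with $|\Lambda'\setminus\Lambda|\le\eta_0R^d$,*
$$\big|\beta(p_{\Lambda,\Lambda'}-p_\infty)-\rho_g\theta/R\big|\le\epsilon/R.$$

Let $\rho_{\rm ext}$ be the particle density in $\Lambda\setminus D$. The two theorems and (3) give the following.

**Corollary (Gibbs–Thomson).** *If $\Delta>\Delta_c$ and $0<|\Lambda'\setminus\Lambda|=o(R^d)$, then each of*
$$\frac{\rho_{\rm ext}-\rho_g}\kappa,\qquad\beta(\mu_{N,\Lambda}-\mu_t),\qquad\frac{\beta(p_{\Lambda,\Lambda'}-p_\infty)}{\rho_g}$$
*equals $\displaystyle\frac{d-1}d\,\frac{w}{\rho_l-\rho_g}\,\frac{1+o(1)}{|D|^{1/d}}$ in canonical probability.*

For $d\ge3$ all these statements are new. For $d=2$ the new parts are the general observables, the chemical potential, and the absence of a lower bound on $|\Lambda'\setminus\Lambda|$. We do not treat $\Delta=\infty$ or decide between the two minimizers at $\Delta_c$. The droplet shape is controlled in $L^1$, whereas [BCK2] controls contours in the plane.

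The main step is a joint large deviation bound for the droplet and the Gaussian background (Proposition 7). Particle insertion then gives exact particle numbers and the chemical potential. A surgery that inserts one layer gives the pressure.

## 2. Notation and quoted results

Distances are in the sup norm, and $Q_r(x)$ is the lattice cube of radius $r$ about $x$. Constants $c,C>0$ do not depend on $L$. An event is *negligible* if, for every $A$, its probability is eventually at most $e^{-AR^{d-1}}$. We often use
$$L^{d-2}\ll L^{d-1}/R\asymp R^d/L\ll R^{d-1}\ll L^{d-1}\ll R^d.\tag{4}$$
Each gap is a power of $L$, so it absorbs any power of $j$.

Let $\phi$ be the FK-Ising measure with edge parameter $1-e^{-\beta/2}$, which is unique by [B3]. Let $\phi_\Lambda$ be the wired measure on the set $E(\Lambda)$ of edges meeting $\Lambda$, with all other edges declared open. It stochastically dominates $\phi$. For a box $\Lambda$, its restriction to $E(\Lambda)$ is $\phi$ conditioned on finitely many surrounding edges being open. See [G] for these facts and for finite energy.

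Attach independent fair bits to the sites. Give each finite cluster the occupation number equal to the bit of its lexicographically first site, and leave infinite clusters vacant. Denote the joint laws by $\mathbb P$ and $\mathbb P_\Lambda$. The resulting $n$ has law $\langle\cdot\rangle_g$ and $P_\Lambda$ respectively. Occupying the infinite cluster under $\mathbb P$ gives $\langle\cdot\rangle_l$. By *variables* we mean edge states and bits.

**(F1) Mixing** ([DGR, Theorem 1.1, Lemma 1.2, Corollary 1.4]; [A] for $d=2$). If $E$ depends on edges in $Q_r(x)$ and $\mathcal G$ is generated by edges outside $Q_{2r}(x)$, then
$$|\phi(E\mid\mathcal G)-\phi(E)|\le Ce^{-cr}\phi(E).$$
Covariances of local functions decay exponentially in $\langle\cdot\rangle_g$.

The same bound holds with bits included, and for $\mathbb P_\Lambda(\cdot\mid\mathcal G)$ when $Q_{2r}(x)\subset\Lambda$. It has the following consequence.

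**(F1′)** Let $\operatorname{dist}(X,\Lambda^c)\ge r$. Under $\mathbb P_\Lambda$, given any variables at distance at least $r$ from $X$, the law of the variables in $X$ is within $C|X|e^{-cr}$ of their $\mathbb P$-law in total variation.

Indeed, both edge laws lie between the free and wired measures on the $r/2$-neighbourhood of $X$. The one-edge marginals of these differ by at most $Ce^{-cr}$ in $X$, and monotone coupling gives the bound.

**(F2) Coarse graining** ([P, Theorem 3.1] with [B2]; [CM] for $d=2$). Let $\mathcal U(Q,h)$ be the event that the configuration restricted to $Q$ has exactly one cluster of diameter at least $h$, and that this *main cluster* touches every face of $Q$. For $C\log r\le h\le r$ we have $\phi(\mathcal U(Q_r,h)^c)\le Ce^{-ch}$. Also, the cluster of the origin is finite with diameter at least $h$ with probability at most $Ce^{-ch}$.

**(F3) Dense percolation** ([LSS], [DP]). Fix $\gamma>0$ and a range. Suppose each point of a site process on $\mathbb Z^d$ is open with probability sufficiently close to one, conditionally on all points beyond that range. Then a cube of side $r$ contains a connected open set of density at least $1-\gamma$, with probability at least $1-Ce^{-cr^{d-1}}$.

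**(F4) Macroscopic Wulff theory** ([CP] with [B2, B3]; see [C, Wo] for treatments including $d=2$). Fix an integer $K$. Let $Q=Q_{KR}(0)$ and $\nu_R=R^{-d}\sum_{x\in Q}n_x\delta_{x/R}$. Set $\mathcal I(\nu)=\mathcal W(U)$ if $\nu=(\rho_g+m1_U)\,dx$ on $[-K,K]^d$, with the boundary of $U$ taken in $\mathbb R^d$. Otherwise set $\mathcal I(\nu)=\infty$. Then $\mathcal I$ has weakly compact level sets, and for weakly closed $\mathcal C$,
$$\limsup R^{1-d}\log P_Q(\nu_R\in\mathcal C)\le-\inf_{\mathcal C}\mathcal I.$$
For $u\ge0$ and $K$ large enough,
$$P_Q(N_Q\ge\rho_g|Q|+muR^d)\ge e^{-(wu^\alpha+o(1))R^{d-1}}.$$

**(F5) Wulff inequality and stability** ([FMP]). The functional $\mathcal W$ is subadditive under unions, and $\mathcal W(U)\ge w|U|^\alpha$. If $|U_i|\to u$ and $\mathcal W(U_i)\to wu^\alpha$, then $\inf_z|U_i\triangle(z+u^{1/d}W)|\to0$.

## 3. The Gaussian background

Fix $f$ and $\psi$. Call a cluster *large* if its diameter is at least $\ell$. Obtain $n^0$ from $n$ by vacating all large clusters, and $n^1$ by occupying them. Both $f_x(n^0)$ and $f_x(n^1)$ are determined by the variables in $Q_{2\ell}(x)$. By (F2), their $\mathbb P$-means are within $Ce^{-c\ell}$ of $\langle f\rangle_g$ and $\langle f\rangle_l$ respectively. Note that $e^{-c\ell}$ decays faster than any power of $V$.

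**Lemma 3.** *Let $\operatorname{dist}(T,\Lambda^c)\ge10\ell$. Let $X_x$, $x\in T$, be uniformly bounded and determined by $Q_{2\ell}(x)$, with $|\mathbb EX_x|\le Ce^{-c\ell}$. Let $\mathcal G$ be generated by variables at distance at least $10\ell$ from $T$. For real $h$ and $y\ge1$,*
$$\mathbb E_\Lambda\big[e^{h\sum_TX_x}\mid\mathcal G\big]\le e^{C|T|(\ell^dh^2+e^{-c\ell}|h|)},\qquad \mathbb P_\Lambda\Big(\Big|\sum_TX_x\Big|\ge y\Big)\le2e^{-cy^2/(\ell^d|T|)}.$$
*The same holds under $\mathbb P$.*

*Proof.* Split $T$ into its $(10\ell)^d$ residue classes modulo $10\ell$. By (F1), the mean of $X_x$ given $\mathcal G$ and the other members of its class is $O(e^{-c\ell})$. Apply Hoeffding's lemma successively within each class, and Hölder's inequality across classes. The tail bound follows by optimizing over $h$. ∎

A cell is *interior* if its distance from $\Lambda^c$ is at least $10j$. For a union $T$ of interior cells put
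$$G^T=R^{-d}\sum_{x\in T}\big(n^0_x-\rho_g,\ \psi_x(f_x(n^0)-\langle f\rangle_g)\big)\in\mathbb R^2.$$
Write $G=(G_1,G_2)$ when $T$ consists of all interior cells. Let $\Gamma$ be the symmetric matrix with
$$\Gamma_{11}=\kappa,\qquad\Gamma_{12}=\chi_f\int\psi,\qquad\Gamma_{22}=\sum_y\langle f;f_y\rangle_g\int\psi^2.$$

**Lemma 4.** *Fix $t\in\mathbb R^2$. Uniformly over such $T$ with $|\Lambda\setminus T|=O(R^d)$, and over $\mathcal G$ as in Lemma 3,*
$$\log\mathbb E_\Lambda\big[e^{R^{d-1}t\cdot G^T}\mid\mathcal G\big]=R^{d-1}\big(\tfrac12t\cdot\Gamma t+o(1)\big).$$

*Proof.* Write the exponent as $R^{-1}\sum_TX_x$. For a cell $B\subset T$, let $X_B$ be the sum of $X_x$ over the sites at distance more than $10\ell$ from $B^c$. Condition on $\mathcal G$ and on any of the other $X_{B'}$. By (F1′) and Taylor's formula, for fixed $h$ the conditional mean of $e^{hX_B/R}$ is
$$1+\frac{h^2\,\mathbb EX_B^2}{2R^2}+O(j^{3d}R^{-3}).$$
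Replacing $n^0$ by $n$ changes $\mathbb EX_B^2$ by $o(1)$. Summability of covariances and uniform continuity of $\psi$ therefore give $\sum_B\mathbb EX_B^2=V(t\cdot\Gamma t+o(1))$. Since $V/R^2\sim R^{d-1}$, successive conditioning yields
$$\log\mathbb E_\Lambda\big[e^{h\sum_BX_B/R}\mid\mathcal G\big]=R^{d-1}\big(\tfrac12h^2\,t\cdot\Gamma t+o(1)\big).$$

The remaining sum $X'$ runs over $O(V\ell/j)$ sites. For each fixed $h$, Lemma 3 gives $\log\mathbb E_\Lambda[e^{hX'/R}\mid\mathcal G]\le C_hR^{d-1}/\ell$. Apply Hölder's inequality to the two decompositions $\sum_TX_x=\sum_BX_B+X'$ and $\sum_BX_B=\sum_TX_x-X'$. Letting the Hölder exponent of the first term tend to one gives the upper and lower bounds. ∎

### Good cells

For $B=jz+[0,j)^d$ put $B^*=Q_{2j}(jz)$. Call $B$ *good* if:

- $\mathcal U(B^*,\ell)$ holds;
- the averages over $B$ of $n_x^0$ and $f_x(n^0)$ are within $1/\ell$ of their gas values;
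- the averages over $B$ of $n_x^1$ and $f_x(n^1)$ are within $1/\ell$ of their liquid values.

Otherwise $B$ is *bad*. By (F2) and Lemma 3, this has $\mathbb P$-probability at most $Ce^{-c\ell}$.

Suppose each of $O(V)$ cells carries an event determined by $B^*$, of $\mathbb P$-probability at most $q=o(1/V)$. Splitting the cells into $9^d$ sublattices and using (F1) gives
$$\mathbb P(\text{at least }y\text{ of these events occur})\le9^d(CVq)^{y/9^d}.\tag{5}$$
For interior cells the same holds under $\mathbb P_\Lambda$. Hence the event
$$\mathrm{Reg}=\{\text{at most }R^{d-1}\ell^{-1/2}\text{ interior cells are bad}\}$$
has negligible complement. By (4), on Reg at most $R^d/j^2$ sites of $\Lambda$ lie outside good interior cells.

For a good cell $B$, let $C_B$ be the cluster containing the main cluster of $B^*$. It is the only large cluster within distance $\ell$ of $B$. It meets $B$, because $n^0\neq n^1$ on $B$. The main clusters of adjacent good cells intersect, since a crossing of one box contains a path of diameter at least $\ell$ in the other.

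Define the *hole* $H$ as the union of the cells contained in $\Lambda$ that meet no infinite cluster. Let $Y$ be the set of sites in large finite clusters. A good interior cell $B$ lies in $H$ exactly when $C_B$ is finite. Near $B$ we have $n=n^0$ if $C_B$ is vacant and $n=n^1$ if it is occupied. So $B\subset D$ exactly when $C_B$ is occupied. Thus on Reg,
$$|D\setminus H|\le R^d/j^2,\qquad|Y\setminus H|\le R^d/j^2.\tag{6}$$

Also on Reg, deleting cells of total volume $O(R^d)$ changes $G$ by $o(1)$. If Reg holds and $|H|=O(R^d)$, summing over cells therefore gives
$$\begin{aligned}R^{-d}(N_\Lambda-\rho_gV)&=G_1+m|\hat D|+o(1),\\ R^{-d}\textstyle\sum_{\Lambda\setminus D}\psi_x(f_x-\langle f\rangle_g)&=G_2+o(1),\\ R^{-d}\textstyle\sum_D(f_x-\langle f\rangle_l)&=o(1).\end{aligned}\tag{7}$$
The error bounds are deterministic.

## 4. The hole

The box is much larger than the droplet, so we first confine $H$ to a few cubes of radius $R$. The use of block renormalization and isoperimetry for this purpose follows the tradition of [P, C].

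**Lemma 5.** *For every $A>0$ there is $C_A$ such that, for large $L$, the following event $\mathrm{Loc}_A$ has $\mathbb P_\Lambda$-probability at least $1-e^{-AR^{d-1}}$. We have $|H|\le C_AR^d$, and for every $\eta\in(0,1)$ there are at most $C_A\eta^{-d}$ points $x_i\in\Lambda$ with*
$$\Big|H\setminus\bigcup_iQ_R(x_i)\Big|\le\eta R^d.$$

*Proof.* The event is increasing in the edge configuration, so we may work under $\phi$.

Fix a large constant $k$, and call $z\in\mathbb Z^d$ open if $\mathcal U(Q_k(kz),k)$ holds. For a cube $Q$, choose a largest cube of points $z$ with $Q_k(kz)\subset Q$. Call $Q$ *solid* if this cube of points contains a connected open set of density at least $1-10^{-d}$, its *giant set*. The main clusters associated with the giant set all lie in one FK cluster, the *core* of $Q$. By (F1)–(F3), a cube of radius $r$ fails to be solid with probability at most $Ce^{-cr^{d-1}}$.

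Counting points gives three facts for large solid cubes. The core of $B^*$ meets $B$. For adjacent cells, $B^*$ and $B'^*$ have the same core. Concentric cubes of radii $r$ and $2r$ have the same core.

Let $R'=j\lfloor R/j\rfloor$. Choose a multiple $r_0\asymp L$ of $R'$ with $\Lambda\subset\mathbf Q=[-r_0,r_0)^d$. By (5) and a union bound, with probability at least $1-e^{-AR^{d-1}}$ both of the following hold:

- all $Q_{2^ir_0}(0)$, $i\ge0$, are solid, so their common core is infinite;
- at most $C_A(R/j)^{d-1}$ cells $B\subset\mathbf Q$ have non-solid $B^*$.

Let $H'$ be the union of the cells of $\mathbf Q$ for which $B^*$ is non-solid or has finite core. Then $H\subset H'$. A cell of $H'$ adjacent to a cell of $\mathbf Q\setminus H'$ has non-solid $B^*$. So the perimeter of $H'$ inside $\mathbf Q$ is $O_A(R^{d-1})$.

If $B^*$ has finite core, at least half of the points $z$ with $kz\in B$ belong to its giant set. These points are missing from the giant set of $Q_{r_0}(0)$. Such cells therefore have density at most $2\cdot10^{-d}+o(1)$, and $|H'|\le|\mathbf Q|/2$. The relative isoperimetric inequality in $\mathbf Q$ now gives $|H'|=O_A(R^d)$.

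Tile $\mathbf Q$ by cubes of side $R'$, and let $\gamma\le\frac12$. The density of $H'$ exceeds $\gamma$ in $O_A(1/\gamma)$ tiles. In any other tile, relative isoperimetry bounds the volume of $H'$ by $C\gamma^{1/d}R$ times its perimeter in that tile. These volumes sum to $O_A(\gamma^{1/d}R^d)$. Take $\gamma=c_A\eta^d$. ∎

For a finite set of sites $X$ define
$$\mathcal W_\delta(X)=\inf\{\mathcal W(U):U\subset\mathbb R^d\text{ bounded},\ |\hat X\setminus U|\le\delta\}.$$
This is increasing in $X$. For a cube $Q$, let $H_Q$ be the union of the cells in $Q$ having no site connected to the boundary of $Q$. Then $\{\mathcal W_\delta(H_Q)\ge a\}$ is a decreasing event of the edges in $Q$. This monotonicity will take care of droplets near the walls of $\Lambda$.

**Lemma 6.** *Fix an integer $K\ge1$, $\delta>0$ and $a\ge0$. Uniformly over $Q=Q_{2KR}(x)$,*
$$\phi(\mathcal W_\delta(H_Q)\ge a)\le e^{-(a-o(1))R^{d-1}}.$$

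*Proof.* Translate the cube and the cell grid so that $x=0$. Call the event $E$, and put $Q'=Q_{5KR}(0)$. By (F1), $\phi(E)\le2\mathbb P_{Q'}(E)$. Define $\mathrm{Reg}'$ as Reg for the box $Q'$, with the same $R,\ell,j$. Its complement is negligible by (5).

Let $O$ be the event that every finite $C_B$, for $B$ a good interior cell of $Q'$, is occupied. On $\mathrm{Reg}'$, these good cells form at most $1+2dR^{d-1}\ell^{-1/2}$ connected components. So there are $o(R^{d-1})$ distinct clusters $C_B$. Neither $E$ nor goodness involves the occupation of large clusters. Hence
$$\mathbb P_{Q'}(E\cap\mathrm{Reg}')\le2^{o(R^{d-1})}\,\mathbb P_{Q'}(E\cap\mathrm{Reg}'\cap O).$$

On the last event, good interior cells have density at least $\rho_g-1/\ell$, and those in $H_Q$ have density at least $\rho_l-1/\ell$. So for each continuous $\varphi\ge0$ on $[-5K,5K]^d$,
$$\int\varphi\,d\nu_R\ge\int\varphi\,(\rho_g+m1_{\hat H_Q})\,dx-o(1).\tag{8}$$

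Fix $0\le a'<a$. We claim that, on this event and for large $L$, $\nu_R$ stays a fixed distance from the compact set $\{\mathcal I\le a'\}$, in a metric for weak convergence. Otherwise there is a sequence of such configurations with $\nu_R\to(\rho_g+m1_U)\,dx$ and $\mathcal W(U)\le a'$. By (8), every weak-$*$ limit of $1_{\hat H_Q}$ in $L^\infty$ is at most $1_U$. Thus $|\hat H_Q\setminus U|\to0$, and eventually $\mathcal W_\delta(H_Q)\le a'$. This contradicts $E$.

Now apply (F4) and let $a'\uparrow a$. ∎

## 5. The two costs add

**Proposition 7.** *For $\delta>0$, $a\ge0$, $t\in\mathbb R^2$ and $v\in\mathbb R$,*
$$\limsup R^{1-d}\log\mathbb P_\Lambda\big(\mathcal W_\delta(H)\ge a,\ t\cdot G\ge v\big)\le-a-v+\tfrac12t\cdot\Gamma t.$$

*Proof.* Fix $A>a+|v|$ and a small $\eta<\delta/2$. It suffices to consider configurations in the event that also satisfy $\mathrm{Reg}\cap\mathrm{Loc}_A$.

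*Separating the cubes.* Start with the at most $q_0=C_A\eta^{-d}$ points of Lemma 5 and with $r=R$. While two points are within distance $9r$, delete one and multiply $r$ by ten. We end with $r=KR$, where $K\le10^{q_0}$, and with points $x_i$ whose cubes $Q_{4r}(x_i)$ are disjoint. Outside $\bigcup_iQ_r(x_i)$ there are at most $\eta R^d$ sites of $H$ and, by (6), at most $2\eta R^d$ sites of $Y$.

*Cutting.* Finite clusters may have thin arms that leave these cubes. By averaging, there is an integer $r'\in[3r/2,2r)$ such that the spheres of radius $r'$ about the $x_i$ together contain at most $6\eta R^{d-1}/K$ sites of $Y$. Let $F$ be the set of edges at these sites. Let $\omega^F$ be the edge configuration with $F$ closed, and put $Q^i=Q_{2r}(x_i)$.

Every cell of $H$ meeting $Q_r(x_i)$ lies in $H_{Q^i}(\omega^F)$. Indeed, an open path from such a cell to the boundary of $Q^i$ lies in $Y$ and crosses the sphere. With $\delta'=\delta/(2q_0)$, subadditivity gives
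$$\sum_i\mathcal W_{\delta'}(H_{Q^i}(\omega^F))\ge a.$$
So there are multiples $a_i\in[0,a]$ of $\eta/q_0$, with $\sum a_i\ge a-\eta$, such that $\omega^F$ belongs to every event $E_i=\{\mathcal W_{\delta'}(H_{Q^i})\ge a_i\}$.

Let $T$ be the union of the interior cells meeting no $Q_{3r}(x_i)$. On Reg we have $G^T=G+o(1)$, so $t\cdot G^T\ge v-\eta$. Closing $F$ does not change $G^T$.

*Probability for fixed data.* Fix $(x_i),r,r',(a_i)$ and $F$. By finite energy, Markov's inequality and Lemma 4,
$$\mathbb P_\Lambda\Big(\omega^F\in\bigcap_iE_i,\ t\cdot G^T\ge v-\eta\Big)\le C^{|F|}e^{R^{d-1}(\frac12t\cdot\Gamma t-v+\eta+o(1))}\,\phi_\Lambda\Big(\bigcap_iE_i\Big).$$
The $E_i$ are decreasing. So, even if some $Q^i$ is not contained in $\Lambda$, (F1) and Lemma 6 give
$$\phi_\Lambda\Big(\bigcap_iE_i\Big)\le\phi\Big(\bigcap_iE_i\Big)\le2^{q_0}\prod_i\phi(E_i)\le e^{-(a-\eta-o(1))R^{d-1}}.$$

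*Counting the data.* There are polynomially many choices apart from $F$. The set $F$ consists of at most $12d\eta R^{d-1}/K$ edges, chosen among at most $Cq_0(KR)^{d-1}$. The logarithm of the number of choices is at most
$$C\,\frac\eta K\log\Big(\frac{Cq_0K^d}\eta\Big)R^{d-1}\le C_A'\,\eta\log(1/\eta)\,R^{d-1},$$
uniformly in $K\ge1$. Sum over the data, let $L\to\infty$, and then let $\eta\to0$. ∎

Put $I(g)=\sup_t(t\cdot g-\frac12t\cdot\Gamma t)$ for $g\in\mathbb R^2$. Completing the square shows that, even for degenerate $\Gamma$,
$$I(g)\ge\frac{g_1^2}{2\kappa}+c\Big(g_2-\frac{\Gamma_{12}}\kappa g_1\Big)^2.\tag{9}$$
Proposition 7 gives exponential tightness of $(\mathcal W_\delta(H),G)$. Choosing $t$ nearly optimal at each point and covering compact sets by finitely many neighbourhoods gives, for closed $\mathcal C\subset[0,\infty)\times\mathbb R^2$,
$$\limsup R^{1-d}\log\mathbb P_\Lambda\big((\mathcal W_\delta(H),G)\in\mathcal C\big)\le-\inf_{(a,g)\in\mathcal C}\{a+I(g)\}.\tag{10}$$

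## 6. Proofs of Theorem 1 and Theorem 2(a)

### Tail asymptotics

The function $J$ is continuous. It is strictly increasing on $[0,\infty)$, as one sees by scaling $u$ and $s$ by a common factor. We first show that for all $s>0$,
$$R^{1-d}\log P_\Lambda(N_\Lambda\ge\rho_gV+sR^d)\to-J(s).\tag{11}$$

For the upper bound, work on $\mathrm{Reg}\cap\mathrm{Loc}_A$ with $A>J(s)$. By (6) and (F5), $|\hat D|\le(\mathcal W_\delta(H)/w)^{1/\alpha}+\delta+o(1)$. By (7), the event in (11) forces $(\mathcal W_\delta(H),G)$ into the closed set
$$\{(a,g):g_1+m(a/w)^{1/\alpha}\ge s-2\delta\}.$$
On this set $a+I(g)\ge J(s-2\delta)$. Use (10) and let $\delta\to0$.

For the lower bound, take a minimizer $u$ and a cube $Q\subset\Lambda$ of radius $KR$, with $K$ large. By FKG and monotonicity in the volume, the probability in (11) is at least
$$P_Q(N_Q\ge\rho_g|Q|+muR^d)\cdot P_\Lambda\Big(\sum_{\Lambda\setminus Q}(n_x-\rho_g)\ge(s-mu)R^d\Big).$$
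The first factor is bounded below by (F4). For the second, let $T$ be the union of the interior cells missing $Q$. Since $n\ge n^0$ and $|\Lambda\setminus(Q\cup T)|=o(R^d)$, the second event contains $\{G_1^T>s-mu+\eta\}$ for any fixed $\eta>0$ and large $L$. By Lemma 4 and the Gärtner–Ellis theorem, the latter has exponential rate $(s-mu+\eta)^2/(2\kappa)$. This proves (11).

### Proof of Theorem 1(a)

We use Widom's insertion identity [Wi]. Put
$$f^\star=(1-n_0)e^{\beta(\mu_t+\sum_{y\sim0}n_y)}-n_0,\qquad \Sigma=\sum_{x\in\Lambda}f^\star_x.$$
Summing over configurations of $k+1$ particles with one particle marked gives
$$\frac{P_\Lambda(k+1)}{P_\Lambda(k)}=1+\frac{E_\Lambda[\Sigma\mid N_\Lambda=k]-1}{k+1}.\tag{12}$$
In either pure state, the DLR equation at the origin gives $\langle f^\star\rangle=0$. For finite $Q\ni0$ it also gives $\langle(f^\star+n_0)\sum_Qn_x\rangle=\langle n_0(\sum_Qn_x-1)\rangle$. Hence
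$$\langle f^\star\rangle_g=\langle f^\star\rangle_l=0,\qquad\chi_{f^\star}=-\rho_g.\tag{13}$$

Let $A=J(s)+1$. Apply (7) and Lemmas 4 and 5 with $f=f^\star$ and $\psi=1$. They give $C_1$ such that
$$P_\Lambda(|\Sigma|>C_1R^d)\le e^{-(A+1)R^{d-1}}.$$
Since $|\Sigma|\le CV$, (12) gives $C_2$ such that, for $k\ge\rho_gV$,
$$P_\Lambda(k)\ge e^{-AR^{d-1}}\quad\Longrightarrow\quad P_\Lambda(k+1)\ge e^{-C_2/R}P_\Lambda(k).\tag{14}$$

Take $\eta<\min(s/2,1/(3C_2))$. By (11) and strict monotonicity of $J$, for large $L$ there is an integer $k\in\rho_gV+[s-2\eta,s-\eta]R^d$ with $P_\Lambda(k)\ge e^{-J(s)R^{d-1}}$. Iterate (14) from $k$ to $N$. This takes at most $3\eta R^d$ steps, so the hypothesis of (14) persists, and
$$P_\Lambda(N)\ge e^{-(J(s)+3C_2\eta)R^{d-1}}.$$
Let $\eta\to0$. The matching upper bound follows from (11). ∎

### Proof of Theorem 1(b)

Fix $\delta>0$. By part (a), (10) and Lemma 5, with conditional probability at least $1-e^{-cR^{d-1}}$ the relations (6) and (7) hold, and there is $(a,g)$ with
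$$a+I(g)\le J(s),\qquad|\mathcal W_\delta(H)-a|<\delta,\qquad|G-g|<\delta.$$
Choose $U$ with $|\hat H\setminus U|\le\delta$ and $\mathcal W(U)\le a+\delta$. For large $L$ we then have $|\hat D\setminus U|\le2\delta$ and $|g_1+m|\hat D|-s|\le2\delta$. All these quantities are bounded. Up to errors that vanish as $\delta\to0$,
$$J(s)\le w|\hat D|^\alpha+\frac{g_1^2}{2\kappa}\le w|U|^\alpha+\frac{g_1^2}{2\kappa}\le\mathcal W(U)+I(g)\le J(s).$$

So every inequality is nearly an equality. In particular, $|\hat D|$ and $|U|$ are close to the same minimizer $u$, and $\mathcal W(U)$ is close to $wu^\alpha$. Hence $|\hat D\triangle U|$ is small, and (F5) gives the shape statement.

Moreover, $g_1$ is close to $s-mu=\kappa\theta$. By (9), $g_2$ is close to $\Gamma_{12}\theta=\theta\chi_f\int\psi$. The remaining claims follow from (7) and $|\Lambda\setminus D|\sim R^{d+1}$. ∎

### Proof of Theorem 2(a)

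The minimizer is now unique. Theorem 1(b) for $f^\star$, together with (13) and $|\Sigma|\le CV$, gives
$$E_\Lambda[\Sigma\mid N_\Lambda=N]=-(\rho_g\theta+o(1))R^d.$$
Since $N\sim\rho_gR^{d+1}$, (12) yields
$$\beta(\mu_t-\mu_{N,\Lambda})=\log\frac{P_\Lambda(N+1)}{P_\Lambda(N)}=-\frac{\theta+o(1)}R.\tag{15}$$
This is the claim. ∎

Since (15) holds along every sequence satisfying (1), it is uniform over any window of $o(R^d)$ particle numbers about $N$.

## 7. Proof of Theorem 2(b)

We first compare two boxes that differ by one layer of $b\asymp L^{d-1}$ sites. By symmetry, the layer is perpendicular to the first axis. We need an error of $o(b/R)$, which by (4) is far smaller than Theorem 1(a) provides. We use the same $R,\ell,j$ in both boxes; this does not affect the estimates above.

### 7.1 The grand canonical term

The next proof combines the GHS argument used in [BCK3] with the sequential formula of [GK].

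**Lemma 8.** *If $\Lambda'$ is $\Lambda$ with one layer added, then*
$$\log Z_G(\Lambda')-\log Z_G(\Lambda)=\beta p_\infty b+O(L^{d-2}).$$

*Proof.* For distinct $x,y$ in a finite set $X$, the FKG and GHS inequalities and the bound $P_X(n_y=0)\ge\frac12$ give
$$0\le\langle n_x\rangle_X-\langle n_x\rangle_{X\setminus\{y\}}=\frac{\langle n_x;n_y\rangle_X}{P_X(n_y=0)}\le2\langle n_x;n_y\rangle_g\le Ce^{-c|x-y|}.$$
Let $\preceq$ be the lexicographic order. Let $\pi$ be the limit of $P_X(n_0=0)$ as $X\uparrow\{y:y\preceq0\}$. Put $\Lambda'_x=\{y\in\Lambda':y\preceq x\}$. Summing the bound over $y$ gives
$$\log\frac{Z_G(\Lambda'_x)}{Z_G(\Lambda'_x\setminus\{x\})}=-\log P_{\Lambda'_x}(n_x=0)=-\log\pi+O(e^{-cd_x}),$$
where $d_x=\operatorname{dist}(x,\{y\notin\Lambda':y\preceq x\})$.

Summing over all $x\in\Lambda'$ identifies $-\log\pi=\beta p_\infty$. By reflection, we may assume that the added layer has the largest first coordinate. Over this layer the errors sum to $O(L^{d-2})$. ∎

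### 7.2 Decoupling across a slab

Let $t$ be a multiple of $j$ in the middle third of the first side of $\Lambda$, and let $|t'-t-20j|\le1$. The *left edges* are the edges of $E(\Lambda)$ lying in $\{x_1\le t\}$. The *right edges* are those lying in $\{x_1\ge t'\}$. Together they are the *outer edges*. The next lemma adapts the blocking idea of [A].

**Lemma 9.** *Uniformly over configurations $\xi$ of the left edges and $\zeta$ of the right edges,*
$$\phi_\Lambda(\xi,\zeta)=e^{O(j^2L^{d-2})}\phi_\Lambda(\xi)\,\phi_\Lambda(\zeta).$$

*Proof.* Let $M=\{t+8j\le x_1\le t+12j\}$. Consider the interior cells $jz+[0,j)^d$ with $jz_1=t+10j$. The union of their cubes $B^*$ is a box $M^\circ\subset M$. Let $F$ consist of the edges of $E(\Lambda)$ lying in $M$ but not in $M^\circ$. Then $|F|=O(j^2L^{d-2})$.

Call a configuration $\gamma$ in $M^\circ$ *blocking* if $\mathcal U(B^*,\ell)$ holds for all these cells. This has $\phi$-probability $1-o(1)$.

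Suppose that $\gamma$ is blocking and $F$ is open. The main clusters are joined to each other and, through $F$, to $\Lambda^c$. An open path crossing $M$ either leaves $M^\circ$ or has a piece of diameter at least $\ell$ in some $B^*$. In both cases it is joined to $\Lambda^c$ within $M$.

Now contract the open edges in $M$ and identify $\Lambda^c$ to one vertex. The remaining edges on the two sides of $M$ share only that vertex, so the two sides are conditionally independent. By finite energy, there are therefore functions $A_\gamma,B_\gamma$ with
$$\phi_\Lambda(\xi,\zeta,\gamma)=e^{O(|F|)}A_\gamma(\xi)B_\gamma(\zeta).$$

Fix $\xi,\xi',\zeta,\zeta'$. By (F1′), the law of $\gamma$ given any of the four left–right pairs is within $o(1)$ of its $\phi$-law in total variation. So there is one blocking $\gamma$ whose four conditional probabilities all lie in $[\frac12\phi(\gamma),2\phi(\gamma)]$. It follows that
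$$\phi_\Lambda(\xi,\zeta)\phi_\Lambda(\xi',\zeta')=e^{O(|F|)}\phi_\Lambda(\xi,\zeta')\phi_\Lambda(\xi',\zeta).$$
Sum over $\xi'$ and $\zeta'$. ∎

### 7.3 Inserting or deleting a layer

**Proposition 10.** *Let $(\Lambda_1,N)$ satisfy (1). Obtain $\Lambda_2$ by changing the first side length by $\sigma\in\{-1,1\}$. There is a sequence $\epsilon_L\to0$ such that*
$$P_{\Lambda_2}\big(|N_{\Lambda_2}-N-\sigma\rho_gb|\le\epsilon_Lb\big)\ge e^{-o(b/R)}P_{\Lambda_1}(N).$$

*Proof.* Given $t$, take $t'=t+20j$ in $\Lambda_1$ and $t'=t+20j+\sigma$ in $\Lambda_2$. Identify the outer edges of the two boxes by shifting the right edges. In either box let
$$S=\{t\le x_1\le t'\},\qquad T=\{t-10j\le x_1\le t'+10j\}.$$
Write $T_i$ for the set $T$ in $\Lambda_i$, so that $|T_2|-|T_1|=\sigma b$. Put $y=R^d/(jL)$. By (4),
$$j^2L^{d-2}+j^{d+1}R^{d-1}/L=o(y),\qquad y\log V=o(b/R).$$

*Step 1: the outer data.* The outer edges determine the finite clusters that avoid $S$. Let $\Xi$ consist of the outer edge states and the occupation numbers of these clusters.

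The laws of $\Xi$ in the two boxes agree up to a factor $e^{O(y)}$. To see this, note that the wired measure of the smaller box is that of the larger box conditioned on certain right edges being open. By Lemma 9, the two left marginals agree up to $e^{O(y)}$. The same holds for the right marginals, by removing the leftmost layer instead. Lemma 9 then compares the joint edge laws. Given the edges, the occupation numbers are independent fair bits in both boxes.

We use two functions of $\Xi$, each the same in both boxes:

- $\mathcal N$ is the number of components, formed by open outer edges between sites of the box, that meet both $S$ and the complement of $T$.
- $\Phi$ is $\sum_{x\notin T}n_x^0$ plus the total size of the occupied large clusters avoiding $S$.

If $Z$ is the total size of the occupied large clusters meeting $S$, then
$$N_{\Lambda_i}=\Phi+\sum_{x\in T_i}n^0_x+Z.\tag{16}$$
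By Lemma 3 and (4), outside a negligible event,
$$\Big|\sum_{x\in T_i}n_x^0-\rho_g|T_i|\Big|\le b/\ell.\tag{17}$$
Here we discarded the $O(j\ell L^{d-2})$ sites within $10\ell$ of the walls. The failure probability is at most $2e^{-cb/j^2}$.

*Step 2: choosing the slab in $\Lambda_1$.* Let $A=J(s)+1$. By Theorem 1(a), the event $\{N_{\Lambda_1}=N\}\cap\mathrm{Reg}\cap\mathrm{Loc}_A$ has probability at least $\frac12P_{\Lambda_1}(N)$. Take a configuration in it.

Use Lemma 5 with $\eta=j^{-2}$, together with (6). All but $2R^d/j^2$ sites of $Y$ lie in $O(j^{2d})$ cubes of radius $R$. There are of order $L/j$ choices of $t$. Only a vanishing fraction of the corresponding sets $T$ meet these cubes, and each site belongs to $O(1)$ of the sets $T$. So for some $t$,
$$|Y\cap T|\le Cy,\qquad\#\{\text{bad interior cells meeting }T\}\le CjR^{d-1}/L.$$

For this $t$ we have $\mathcal N\le Cy$. Indeed, each component counted by $\mathcal N$ crosses the layer of cells with $jz_1=t-5j$ or the layer with $jz_1=t+25j$. The bad and non-interior cells of these layers contain $O(j^{d+1}R^{d-1}/L+j^2L^{d-2})$ sites, which bounds the number of components meeting them. Any other component contains the main cluster of a good cell of one of these layers. It then contains the main clusters of the entire connected set of good interior cells through that cell in that layer. There are at most $2+CjR^{d-1}/L$ such sets.

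Now close all open edges at sites of $Y\cap S$, keeping $n$ fixed. Afterwards no large finite cluster meets $S$, so $Z=0$. Each closed edge increases $\mathcal N$ by at most one.

The joint weight of a compatible pair of edge and particle configurations is a product of Bernoulli edge weights. Closing edges preserves compatibility, so the weight changes by a factor at least $e^{-Cy}$. There are at most $e^{Cy\log V}$ choices of $t$ and of the closed set. Hence for some deterministic $t$,
$$\mathbb P_{\Lambda_1}(N_{\Lambda_1}=N,\ Z=0,\ \mathcal N\le Cy)\ge e^{-o(b/R)}P_{\Lambda_1}(N).$$

The right side is at least $e^{-AR^{d-1}}$, so negligible events may be removed. By (16) and (17), the event
$$\mathcal O=\{|\Phi+\rho_g|T_1|-N|\le b/\ell,\ \mathcal N\le Cy\}$$
has $\mathbb P_{\Lambda_1}$-probability at least $e^{-o(b/R)}P_{\Lambda_1}(N)$.

*Step 3: filling the slab in $\Lambda_2$.* The event $\mathcal O$ depends only on $\Xi$. By Step 1, the same lower bound holds for $\mathbb P_{\Lambda_2}(\mathcal O)$.

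At most $\mathcal N$ finite clusters meet both $S$ and $\Lambda_2\setminus T_2$. Their occupation numbers are not part of $\Xi$. Requiring all of them to be vacant therefore multiplies the probability by at least $2^{-Cy}$. We may also require Reg and (17), whose complements are negligible.

Now every cluster contributing to $Z$ is contained in $T_2$. Let $x$ be a site of such a cluster. If the cell of $x$ and the next fifty cells in the first coordinate direction were all good and interior, the cluster would meet all of them and leave $T_2$. So $x$ is within $Cj$ of a bad interior cell or of a wall. Hence
$$Z\le Cj^dR^{d-1}+Cj^2L^{d-2}=o(b).$$
By (16), (17) and the definition of $\mathcal O$, we get $N_{\Lambda_2}=N+\sigma\rho_gb+o(b)$. ∎

### 7.4 Conclusion

Since $b=o(R^d)$, (15) gives, uniformly for $|k|\le b$,
$$P_{\Lambda_2}(N+k)=P_{\Lambda_2}(N)\,e^{-\theta k/R+o(b/R)}.$$
Insert this into Proposition 10 and use $\log b=o(b/R)$. We obtain
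$$\log\frac{P_{\Lambda_2}(N)}{P_{\Lambda_1}(N)}\ge(\sigma\rho_g\theta-o(1))\frac bR.$$
Exchanging the two boxes gives the opposite inequality. So if $\Lambda'$ is $\Lambda$ with one layer added, Lemma 8 and (4) give
$$\log\frac{Z_C(N,\Lambda')}{Z_C(N,\Lambda)}=\log\frac{Z_G(\Lambda')}{Z_G(\Lambda)}+\log\frac{P_{\Lambda'}(N)}{P_\Lambda(N)}=b\Big(\beta p_\infty+\frac{\rho_g\theta+o(1)}R\Big).\tag{18}$$

Now let $\Lambda'\supsetneq\Lambda$ be any box with $|\Lambda'\setminus\Lambda|=o(R^d)$. It is reached from $\Lambda$ by adding one layer at a time. Up to translation, every sequence of intermediate boxes satisfies (1) with the same $s$. Hence (18) holds uniformly over the steps, and summing gives
$$\beta(p_{\Lambda,\Lambda'}-p_\infty)=\frac{\rho_g\theta+o(1)}R.$$
If Theorem 2(b) failed for some $\epsilon$, there would be a sequence of counterexamples with $L\to\infty$ and $|\Lambda'\setminus\Lambda|/R^d\to0$. The last display rules this out. ∎

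## References

[A] K. S. Alexander, On weak mixing in lattice models, *Probab. Theory Relat. Fields* 110 (1998).

[BCK1] M. Biskup, L. Chayes, R. Kotecký, On the formation/dissolution of equilibrium droplets, *Europhys. Lett.* 60 (2002).

[BCK2] M. Biskup, L. Chayes, R. Kotecký, Critical region for droplet formation in the two-dimensional Ising model, *Commun. Math. Phys.* 242 (2003).

[BCK3] M. Biskup, L. Chayes, R. Kotecký, A proof of the Gibbs-Thomson formula in the droplet formation regime, *J. Stat. Phys.* 116 (2004); arXiv:math-ph/0302031.

[B1] T. Bodineau, The Wulff construction in three and more dimensions, *Commun. Math. Phys.* 207 (1999).

[B2] T. Bodineau, Slab percolation for the Ising model, *Probab. Theory Relat. Fields* 132 (2005).

[B3] T. Bodineau, Translation invariant Gibbs states for the Ising model, *Probab. Theory Relat. Fields* 135 (2006).

[C] R. Cerf, *The Wulff Crystal in Ising and Percolation Models*, Lecture Notes in Math. 1878, Springer, 2006.

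[CP] R. Cerf, Á. Pisztora, On the Wulff crystal in the Ising model, *Ann. Probab.* 28 (2000).

[CM] O. Couronné, R. J. Messikh, Surface order large deviations for 2D FK-percolation and Potts models, *Stochastic Process. Appl.* 113 (2004).

[DP] J.-D. Deuschel, Á. Pisztora, Surface order large deviations for high-density percolation, *Probab. Theory Relat. Fields* 104 (1996).

[DS] R. L. Dobrushin, S. B. Shlosman, Large and moderate deviations in the Ising model, in *Probability Contributions to Statistical Mechanics*, AMS, 1994.

[DGR] H. Duminil-Copin, S. Goswami, A. Raoufi, Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature, *Commun. Math. Phys.* 374 (2020).

[FMP] A. Figalli, F. Maggi, A. Pratelli, A mass transportation approach to quantitative isoperimetric inequalities, *Invent. Math.* 182 (2010).

[GK] D. Gamarnik, D. Katz, Sequential cavity method for computing free energy and surface pressure, *J. Stat. Phys.* 137 (2009).

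[G] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[IS] D. Ioffe, R. H. Schonmann, Dobrushin–Kotecký–Shlosman theorem up to the critical temperature, *Commun. Math. Phys.* 199 (1998).

[LSS] T. M. Liggett, R. H. Schonmann, A. M. Stacey, Domination by product measures, *Ann. Probab.* 25 (1997).

[P] Á. Pisztora, Surface order large deviations for Ising, Potts and percolation models, *Probab. Theory Relat. Fields* 104 (1996).

[Wi] B. Widom, Some topics in the theory of fluids, *J. Chem. Phys.* 39 (1963).

[Wo] M. Wouts, Surface tension in the dilute Ising model. The Wulff construction, *Commun. Math. Phys.* 289 (2009).
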